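\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tO}{\widetilde O}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\block}{\mathsf{block}}
\newcommand{\bag}{\mathsf{bag}}
\newcommand{\adh}{\mathsf{adh}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}

\title{Connectivity Oracles Under Vertex Failures\\ with Near-Optimal Update Time Independent of the Graph Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a deterministic \emph{connectivity oracle under vertex failures} that processes $k$ failed vertices in $O(k^2\log^2k)$ time and then answers each query in $O(k)$ time. Neither bound depends on the number of vertices $n$, and both are conditionally optimal up to $k^{o(1)}$ factors. The oracle takes $O(k^2n\log^3n)$ space and is built in $O(m)+\tO(k^2n)$ time.

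The best previous oracle with near-linear space and $n$-independent update time, due to Li, Long, Pidugu, Saranurak and Wang, needs $O(k^4)$ update time, $O(k^3)$ query time and more than $k^{O(k^2)}n$ preprocessing time. We avoid its unbreakable decomposition and work on a DFS tree, using two new ideas: (i) a path decomposition under which one failure invalidates only $O(\log k)$ precomputed bicliques, and (ii) \emph{fused rings}, which replace range searching by dictionary lookups. A second oracle attains $O(k^2n)$ space, exactly linear in $n$, with $O(k^4)$ update time and $O(k)$ query time.
\end{abstract}

\section{Introduction}

A \emph{connectivity oracle under vertex failures} stores an undirected graph so that, once a small batch of vertices has been removed, it can tell quickly which of the remaining vertices are still connected. When few vertices fail in a very large graph, one would like the cost of handling them to depend on the number of failures alone.

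\paragraph{Problem.} The oracle works in three phases.
\begin{itemize}
\item \textbf{Preprocess:} It receives a graph $G=(V,E)$ with $n$ vertices and $m$ edges, and a bound $k$.
\item \textbf{Update:} It receives a set $F\subseteq V$ of at most $k$ failed vertices, which replaces any earlier failure set.
\item \textbf{Query:} It receives $u,v\in V$ and reports whether they are connected in $G-F$.
\end{itemize}
We use $\tO(\cdot)$ to suppress factors polylogarithmic in $n$.

\paragraph{Oracles whose update time grows with $n$.}
Duan and Pettie~\cite{DP10,DP20} gave the first oracles for general $k$. Long and Saranurak~\cite{LS22} reached $k^2n^{o(1)}$ update time and $O(k)$ query time. Under standard conjectures and with polynomial preprocessing, update and query together need $k^{2-o(1)}$ time~\cite{LS22}, and a query needs $k^{1-o(1)}$ time if updates take $\poly(k)n^{o(1)}$ time~\cite{HKNS15}. Long and Wang~\cite{LW24} made the overhead in the update time polylogarithmic. Most recently, Bhattacharya, Farokhnejad, Saranurak and Wang~\cite{BFSW26} obtained $O(k^2\log^3n\log^4(k\log n))$ update time with $\tO(km)$ preprocessing. A simpler oracle of Kosinas~\cite{Kos23}, based on DFS trees, has update time $O(k^4\log n)$.

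\paragraph{Oracles whose update time does not.}
For $k\le3$ an optimal oracle is known~\cite{Kos25}. For general $k$, the randomized oracle of van den Brand and Saranurak~\cite{BS19} has update time $O(k^\omega)$ but quadratic space. Pilipczuk et al.~\cite{PSSTV22} used unbreakable decompositions, paying either quadratic space or time doubly exponential in $k$. Li, Long, Pidugu, Saranurak and Wang~\cite{LLPSW26} refined that approach to near-linear space and $\poly(k)$ time; see Table~\ref{tbl}. They left three questions open.
\begin{enumerate}
\item Is $\poly(k)$ update and query time possible with $\tO(n\,\poly(k))$ space and $\tO(m\,\poly(k))$ preprocessing?
\item Can an $n$-independent update time be as small as $O(k^2)$, ideally with $O(k)$ query time?
\item Is $\poly(k)$ update and query time possible with $O_k(n)$ space and $\tO_k(m)$ preprocessing?
\end{enumerate}

\paragraph{Our results.}
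Our main theorem answers the first question, and with the same oracle answers the second up to a factor $\log^2k$.

\begin{theorem}[Main theorem]\label{thm:main}
There is a deterministic vertex-failure connectivity oracle with $O(k^2n\log^3n)$ space, $O(m)+\tO(k^2n)$ preprocessing time, $O(k^2\log^2k)$ update time and $O(k)$ query time. If only $d$ vertices fail, where $2\le d\le k$, then the update takes $O(d^2\log^2d)$ time and a query takes $O(d)$ time.
\end{theorem}

Compared with the main theorem of~\cite{LLPSW26}, the update time falls from $k^4$ to $k^2\log^2k$, the query time falls from $k^3$ to $k$, and the preprocessing is no longer exponential in $k$. The update time also improves on the $n$-dependent bound of~\cite{BFSW26} for every $k$. The price is space: we have a factor $\log^3n$ where~\cite{LLPSW26} has an inverse Ackermann factor, and we use a factor $k$ more than~\cite{BFSW26} when $m\ge kn$.

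Our second theorem answers the third question. It is at least as good as both oracles of~\cite{LLPSW26} in all four parameters.

\begin{theorem}[Linear space]\label{thm:linear}
There is a deterministic vertex-failure connectivity oracle with $O(k^2n)$ space, $k^{O(k^2)}n+O(m+k^3n\log n)$ preprocessing time, $O(k^4)$ update time and $O(k)$ query time.
\end{theorem}

\begin{table}[t]
\centering\footnotesize
\renewcommand{\arraystretch}{1.4}
\setlength{\tabcolsep}{3.5pt}
\begin{tabular}{|l|c|c|c|c|}
\hline
 & Space & Preprocessing & Update & Query\\
\hline\hline
\cite{BFSW26} & $O(m\log^3n)$ & $O(km\log^3n)$ & $O(k^2\log^3n\log^4(k\log n))$ & $O(k)$\\
\hline\hline
\cite{BS19} & $O(n^2)$ & $O(n^\omega)$ & $O(k^\omega)$ & $O(k^2)$\\
\hline
\cite{PSSTV22} & $2^{2^{O(k)}}n$ & $2^{2^{O(k)}}mn^2$ & $2^{2^{O(k)}}$ & $2^{2^{O(k)}}$\\
 & $n^2\poly(k)$ & $k^{O(k)}\poly(n)$ & $\poly(k)$ & $\poly(k)$\\
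\hline
\cite{LLPSW26} & $O(k^2n\alpha_c(n))$ & $k^{O(k^2)}n+O(m)+\tO(k^6n)$ & $O(k^4)$ & $O(k^3)$\\
 & $2^{O(k^2)}n+O(k^2n\alpha_c(n))$ & $k^{O(k^2)}n+O(m)+\tO(k^6n)$ & $O(k^6)$ & $O(k)$\\
\hline
\textbf{Thm.~\ref{thm:main}} & $O(k^2n\log^3n)$ & $O(m)+\tO(k^2n)$ & $O(k^2\log^2k)$ & $O(k)$\\
\textbf{Thm.~\ref{thm:linear}} & $O(k^2n)$ & $k^{O(k^2)}n+O(m)+\tO(k^3n)$ & $O(k^4)$ & $O(k)$\\
\hline
\end{tabular}
\caption{A recent $n$-dependent oracle (first row) and the oracles for general $k$ with $n$-independent update time. All except~\cite{BS19} are deterministic. The function $\alpha_c$ is an inverse Ackermann function of fixed level $c$, and $\omega$ is the exponent of matrix multiplication.}
\label{tbl}
\end{table}

\paragraph{Techniques.}
From Kosinas~\cite{Kos23} we take the DFS framework and the query procedure. From Duan and Pettie~\cite{DP20} we take the idea of replacing parts of the graph by artificial edges. From Long and Saranurak~\cite{LS22} we take the idea of arranging these edges in bicliques, so that invalid ones can be subtracted inside a binary search. The new ingredients are a variant of heavy path decomposition~\cite{ST83} that makes few bicliques invalid (Lemma~\ref{lem:tokens}), and the fused rings (Lemmas~\ref{lem:count} and~\ref{lem:fuse}). Theorem~\ref{thm:linear} keeps the framework of~\cite{PSSTV22,LLPSW26}. It gains by computing cheaper torsos, packing them into words, and answering queries on a DFS tree.

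\paragraph{Organization.}
Section~\ref{sec:overview} outlines the ideas, and Section~\ref{sec:prelim} fixes notation and tools. Section~\ref{sec:prep} builds the data structure. Section~\ref{sec:update} gives the update and query algorithms and proves Theorem~\ref{thm:main}. Section~\ref{sec:linear} proves Theorem~\ref{thm:linear}, and Section~\ref{sec:open} lists what remains open.

\section{Overview}\label{sec:overview}

\paragraph{The DFS framework.}
Deleting $F$ from a DFS tree leaves at most $k$ \emph{inner} pieces, which have a failed vertex below them, and possibly many \emph{hanging} subtrees. If we know which inner pieces are connected, queries take $O(k)$ time. The difficulty is that inner pieces may be connected through hanging subtrees, which are too numerous to inspect.

\paragraph{Links.}
We summarize the connections that subtrees provide by bicliques, called \emph{links}. Each link is justified by a connected set of vertices, its \emph{zone}, and is invalid if a vertex of the zone fails. With an ordinary heavy path decomposition and whole subtrees as zones, a vertex lies in up to $\log n$ zones. But a zone only has to reach $k+1$ particular back edges. We steer the paths toward those edges, and then every vertex lies in $O(\log k)$ zones.

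\paragraph{Fused rings.}
It remains to count the links between $O(k)$ intervals of the preorder. This is a two-dimensional range searching problem. Such problems contain predecessor search, which in near-linear space needs time growing with $n$~\cite{PT06}. We therefore give up on answering all range queries.

Fix a balanced hierarchy of intervals. The failures cut the vertex set into $O(k)$ \emph{rings}, each an interval of the hierarchy minus a smaller one, so a ring has a left and a right side. Counts for both sides \emph{together} can be tabulated in near-linear space. Telling the sides apart is expensive only when many intervals are linked to both. In that case $k$ failures cannot separate the two sides, so there is no need to tell them apart.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Model and tools.}
We use a word RAM with $\Theta(\log n)$-bit words and measure space in words. We rely on the following deterministic results.
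\begin{itemize}
\item In linear time one can find a subgraph with at most $(k+1)n$ edges that has the same components as $G$ after the deletion of any $k$ or fewer vertices~\cite{NI92}.
\item A static dictionary on $N$ keys of $O(\log n)$ bits takes $O(N)$ space, is built in $O(N\log N)$ time, and answers lookups in $O(1)$ time~\cite{HMP01}.
\item After linear preprocessing of a tree, lowest common ancestor (LCA) and level ancestor queries take $O(1)$ time~\cite{HT84,BF04}.
\item Range trees~\cite{Ben79} on $N\le\poly(n)$ points in constant dimension are built in $\tO(N)$ time. They count the points in a box in $\tO(1)$ time, and list them in order of any chosen coordinate in $\tO(1)$ time per point. We use them only during preprocessing.
\end{itemize}

\paragraph{Graphs.}
We first sparsify $G$. We then add a vertex $\rho$ adjacent to one vertex of each component, add $\rho$ to every failure set, and increase $k$ by one. From now on, $G$ is connected and has $O(kn)$ edges, $2\le k\le n$, $\rho\in F$ and $|F|\le k$. A vertex outside $F$ is a \emph{survivor}.

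\paragraph{DFS trees.}
Let $T$ be a DFS tree rooted at $\rho$, so every edge of $G$ joins an ancestor and a descendant. Let $T(v)$ be the set of descendants of $v$, including $v$. Order the children of each vertex so that the \emph{last child} has a largest subtree, and identify vertices with their preorder numbers. Each $T(v)$ is then an interval. Of two vertices on one root-to-leaf path, the smaller is the ancestor.

Let $N(v)$ be the set of proper ancestors of $v$ that have a neighbor in $T(v)$. Let $A(v)$ consist of the $k+1$ smallest elements of $N(v)$, or all of them if there are fewer. If $N(v)$ contains a survivor, its smallest survivor lies in $A(v)$. For $a\in A(v)$, fix a neighbor $w(v,a)\in T(v)$ of $a$. Every element of $A(v)$ is a neighbor of $v$ or lies in $A(c)$ for a child $c$ of $v$. So all these sets and witnesses can be computed bottom-up in $O(kn\log n)$ time, and they take $O(kn)$ space.

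\paragraph{Inner and hanging pieces.}
A \emph{piece} is a component of $T-F$. Its root $c$ is a child of a failed vertex. The piece is \emph{inner} if $T(c)\cap F\neq\emptyset$. Otherwise it equals $T(c)$ and is \emph{hanging}. Each inner piece contains the parent of a failed vertex, so there are at most $k$ of them. For a hanging piece $T(c)$, all neighbors outside it lie in $N(c)$. Each survivor in $N(c)$ is an ancestor of a failed vertex, and hence lies in an inner piece.

The root of the piece of a survivor $u$ can be found in $O(k)$ time: scan $F$ for the nearest failed ancestor of $u$, and take its child toward $u$ by a level ancestor query. Another scan tells whether the piece is inner. Applying this to the parents of failed vertices lists the inner pieces in $O(k^2)$ time.

\begin{lemma}[after \cite{Kos23}]\label{lem:query}
Suppose the inner pieces are labeled so that two have the same label exactly when they are connected in $G-F$. Then a query takes $O(k)$ time.
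\end{lemma}
\begin{proof}
We compute a name for the component of each surviving query vertex $u$. If its piece is inner, the name is the label. Otherwise the piece is some $T(c)$, and we scan $A(c)$, using a bit array for $F$. If $A(c)$ has a survivor $a$, then $u$ is connected to $a$, which lies in an inner piece, and we take that label. If not, then $N(c)\subseteq F$, so $T(c)$ is a whole component of $G-F$, and we name it by $c$.
\end{proof}

\section{Preparing the connectivity oracle}\label{sec:prep}

\subsection{Preferred paths and links}

Every non-leaf vertex of $T$ will have one \emph{preferred} child, which need not be its last child. The root and the non-preferred children are called \emph{heads}. For a head $h$, let $P(h)$ be the path that starts at $h$ and follows preferred children. A head whose parent lies on $P(h)$ is a \emph{subhead} of $h$. Put $\lambda=\lfloor\log_{3/2}(4k+4)\rfloor$.

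\begin{lemma}\label{lem:tokens}
In $\tO(kn)$ time one can choose the preferred children so that, for every head $h$ and every $a\in A(h)$, the tree path from $h$ to $w(h,a)$ contains at most $\lambda$ heads other than $h$.
\end{lemma}
\begin{proof}
We process $T$ top-down and move weighted tokens along it. On entering a head $h$, we first multiply the weight of every arriving token by $3/2$. We then create, for each $a\in A(h)$, a token of weight $1$ with destination $w(h,a)$. At any vertex $v$, tokens with destination $v$ are discarded, and each other token is sent to the child toward its destination. We prefer a child that is sent the largest total weight.

We claim that the total weight at a vertex never exceeds $4(k+1)$. There are no tokens at $\rho$. A preferred child receives at most the weight of its parent. Any other child is sent at most half of that weight, so its total is at most $\frac32\cdot2(k+1)+(k+1)=4(k+1)$. This proves the claim.

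A token that enters $j$ heads after its creation has weight $(3/2)^j\le4(k+1)$, so $j\le\lambda$. All weights are at least $1$, so each vertex sees $O(k)$ tokens, and we route each by binary search among the children. After scaling by $2^\lambda$ the weights are integers of $O(\log k)$ bits.
\end{proof}

For a head $h\ne\rho$, define
\begin{align*}
Z(h)&=\{v\in T(h):\text{the tree path from $h$ to $v$ has at most $\lambda+1$ heads other than $h$}\},\\
B(h)&=\{y\in N(h): y\text{ has a neighbor on }P(h),\text{ or }y\in A(g)\text{ for a subhead $g$ of $h$}\}.
\end{align*}
A \emph{link} is a triple $\gamma=(A_\gamma,B_\gamma,Z_\gamma)$ of one of two kinds. There is a link $(A(h),B(h),Z(h))$ for each head $h\neq\rho$, and a link $(\{a\},\{b\},\emptyset)$ for each edge $ab$ of $G$ with $a<b$. In both cases $|A_\gamma|\le k+1$, and $A_\gamma\cup B_\gamma$ lies on one root-to-leaf path. The \emph{zones} $Z_\gamma$ are not stored. A link is \emph{dead} if $Z_\gamma\cap F\ne\emptyset$ and \emph{live} otherwise. Put
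\[
r=(\lambda+2)k=O(k\log k),\qquad \tau=r+1 .
\]

\begin{lemma}\label{lem:links}
The links can be computed in $\tO(kn)$ time and have the following properties.
\begin{enumerate}
\item $\sum_\gamma(|A_\gamma|+|B_\gamma|)=O(kn)$ and $\sum_\gamma|A_\gamma||B_\gamma|=O(k^2n)$.
\item If $\gamma$ is live, all survivors in $A_\gamma\cup B_\gamma$ are connected in $G-F$.
\item At most $r$ links are dead, and they can be listed in $O(r)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
Each edge contributes to $B(h)$ only for the path $P(h)$ containing its deeper end. Each set $A(g)$ contributes only to the head of which $g$ is a subhead. This gives the running time and Property~1.

Property~2 is clear for edges. For a head $h$, the set $Z(h)$ is connected in $T$ and contains $P(h)$. By Lemma~\ref{lem:tokens} it also contains $w(h,a)$ for all $a\in A(h)$, and $w(g,a)$ for all subheads $g$ of $h$ and all $a\in A(g)$. So every vertex of $A(h)\cup B(h)$ has a neighbor in $Z(h)$.

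Finally, $v\in Z(h)$ exactly when $h$ is among the $\lambda+2$ nearest heads on the path from $v$ to the root. We list these heads by storing with each vertex the head of its path.
\end{proof}

The next lemma shows that live links account for the connections through a subtree without failures.

\begin{lemma}\label{lem:chain}
Let $c$ be a head with $T(c)\cap F=\emptyset$, and let $y\in N(c)\setminus F$ be other than the smallest element of this set. Then there are a live link $\gamma$ and a vertex $a\in N(c)\setminus F$ with $a<y$, $a\in A_\gamma$ and $y\in B_\gamma$.
\end{lemma}
\begin{proof}
The vertex $y$ has a neighbor on $P(g)$ for some head $g\in T(c)$, and then $y\in B(g)$. Among the heads $g\in T(c)$ with $y\in B(g)$, choose one of minimum depth. Its link is live because $Z(g)\subseteq T(c)$. If $g=c$, let $a$ be the smallest survivor of $N(c)$, which lies in $A(c)$.

Otherwise $g$ is a subhead of some $g'\in T(c)$, and $y\in N(g')$. By minimality $y\notin B(g')$, so $y\notin A(g)$. Since $y\in N(g)$, the set $A(g)$ consists of $k+1$ vertices smaller than $y$. One of them, $a$, is a survivor. It is an ancestor of $y$ and has a neighbor in $T(g)\subseteq T(c)$, so $a\in N(c)$.
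\end{proof}

\subsection{Cells and rings}

We next build a standard balanced hierarchy on the preorder. A \emph{spine} is a maximal path of $T$ that follows last children. A root-to-leaf path meets $O(\log n)$ spines. Let $\block(v)$ be $T(v)$ minus the subtree of the last child of $v$, with $\block(v)=\{v\}$ for a leaf.

\begin{lemma}\label{lem:cells}
In $\tO(n)$ time one can build a binary tree of height $O(\log n)$ whose nodes, called \emph{cells}, are intervals of vertices, with the following properties. The root is $V$, the leaves are the singletons, and each other cell is split between its two children. Every $\block(v)$ is a cell, and so is $T(t)$ for the top vertex $t$ of every spine.
\end{lemma}
\begin{proof}
For a spine with top $t$, the interval $T(t)$ is a concatenation of items, namely the blocks of the spine's vertices. The interval $\block(v)$ is also a concatenation of items, namely $\{v\}$ and the sets $T(c)$ for the non-last children $c$ of $v$. Each such $c$ is the top of a spine.

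Given a concatenation of two or more items, use at most two binary splits to cut out the item containing the median vertex. Recurse on this item and on the remainders to its left and right, each of which has at most half the size. On the way to a leaf $\{v\}$, each such round halves the size or isolates an item containing $v$. Only $O(\log n)$ items contain $v$, at most two per spine above it besides $\{v\}$ itself.
\end{proof}

There are $O(n)$ cells, and any two are nested or disjoint. Let $D=O(\log n)$ be the largest number of cells containing one vertex. We write $\beta<\alpha$ if the cell $\beta$ lies entirely to the left of the cell $\alpha$. For vertex sets $X$ and $Y$, let
\[
\Gamma(X,Y)=\{\gamma: B_\gamma\cap X\neq\emptyset\text{ and }A_\gamma\cap Y\ne\emptyset\}.
\]

A \emph{ring} is a pair of cells $(\alpha,\alpha')$ with $\alpha'\subsetneq\alpha$. There are $O(nD)$ rings. The \emph{sides} $L$ and $R$ of the ring are the parts of $\alpha$ to the left and to the right of $\alpha'$. One of them may be empty. The ring is \emph{fused} if
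\begin{equation}\label{eq:fused}
\sum_{\beta<\alpha}\min\{\tau,\,|\Gamma(L,\beta)|,\,|\Gamma(R,\beta)|\}\;>\;\Theta,
\qquad\text{where }\Theta=D\,\bigl(5k\tau+r(k+1)\bigr).
\end{equation}
This condition does not depend on $F$. Note that $\Theta=O(k^2\log k\log n)$.

\subsection{Counting links}

We will count links only for certain sets $Q$, called \emph{probes}. Each probe has an \emph{outer cell} and a family of \emph{relevant} cells.
\begin{itemize}
\item Every cell $\alpha$ is a probe with outer cell $\alpha$. All cells are relevant to it.
\item A fused ring $(\alpha,\alpha')$ has the single probe $L\cup R$. Any other ring $(\alpha,\alpha')$ has its nonempty sides as probes. The outer cell is $\alpha$. A cell $\beta$ is relevant if $\beta<\alpha$, or $\beta\subseteq\alpha'$, or $\beta\supseteq\alpha'$.
\end{itemize}

\begin{lemma}\label{lem:count}
In $\tO(k^2n)$ time one can determine the fused rings and build a structure of size $O(k^2n\log^3n)$ that supports the following operations. Here $Q$ is a probe, and $J$ is a prefix or a suffix of a given cell $\beta$.
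\begin{enumerate}
\item Given a link $\gamma$, decide in $O(1)$ time whether $B_\gamma$ meets $Q$, or whether $A_\gamma$ meets $J$.
\item If $\beta$ is relevant to $Q$, compute $\min\{\tau,|\Gamma(Q,J)|\}$ in $O(\log k)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
For each link $\gamma$ and cell $\alpha$, store in a dictionary the minimum and maximum of $A_\gamma\cap\alpha$ and of $B_\gamma\cap\alpha$, when these sets are nonempty. This takes $O(knD)$ space. It supports the first operation, because a probe is the union of a prefix and a suffix of its outer cell, one of which may be empty.

\medskip\noindent\emph{Sketches.}
Let $\Lambda$ be a set of links $\gamma$ with $A_\gamma\cap\beta\neq\emptyset$. Its \emph{sketch} consists of the $2\tau$ smallest values $\min(A_\gamma\cap\beta)$ and the $2\tau$ largest values $\max(A_\gamma\cap\beta)$, sorted and with multiplicity. If $|\Lambda|<2\tau$ we keep all values. The sketch has size $O(\min\{\tau,|\Lambda|\})$. A binary search in it returns, in $O(\log k)$ time, the minimum of $2\tau$ and the number of $\gamma\in\Lambda$ with $A_\gamma\cap J\ne\emptyset$.

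\medskip\noindent\emph{What is stored.}
For every two cells with $\Gamma(\alpha,\beta)\neq\emptyset$, a dictionary holds a \emph{base entry}. It consists of the sketch of $\Gamma(\alpha,\beta)$ and one sample link from this set.

For a probe $Q$ of a ring $(\alpha,\alpha')$ and a relevant cell $\beta$, put
\[
\Delta=\Gamma(\alpha,\beta)\setminus\Gamma(Q,\beta),\qquad s(Q,\beta)=\min\{\tau,\,|\Gamma(Q,\beta)|,\,|\Delta|\}.
\]
If $s(Q,\beta)>0$, the dictionary holds a \emph{record} for $(Q,\beta)$. The record is the sketch of $\Delta$ if $s(Q,\beta)=|\Delta|$, and the sketch of $\Gamma(Q,\beta)$ otherwise, together with a bit saying which. In both cases its size is $O(s(Q,\beta))$.

\medskip\noindent\emph{The second operation.}
Let $\alpha$ be the outer cell of $Q$. If $(\alpha,\beta)$ has no base entry, the answer is $0$. If $Q=\alpha$, we use the base sketch. Otherwise there are three cases.
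\begin{itemize}
\item The record is the sketch of $\Gamma(Q,\beta)$. We use it directly.
\item The record is the sketch of $\Delta$. Then $|\Delta|\le\tau$, so we obtain the exact number $e\le\tau$ of links $\gamma\in\Delta$ with $A_\gamma\cap J\neq\emptyset$. Since $|\Gamma(Q,J)|=|\Gamma(\alpha,J)|-e$, the answer is $\min\{\tau,\ \min\{2\tau,|\Gamma(\alpha,J)|\}-e\}$.
\item There is no record. Then $\Gamma(Q,\beta)$ is empty or equal to $\Gamma(\alpha,\beta)$. We find out which by testing the sample link against $Q$, and return $0$ or use the base sketch.
\end{itemize}

\noindent\emph{Space.}
Let $\vol(\alpha)=\sum_\beta|\Gamma(\alpha,\beta)|$. By Lemma~\ref{lem:links},
\[
\sum_\alpha\vol(\alpha)\le D^2\sum_\gamma|A_\gamma||B_\gamma|=O(k^2nD^2),
\]
which bounds the size of the base entries. There are $O(nD^2)$ triples $(\alpha,\alpha',\beta)$ with $\alpha'\subsetneq\alpha$ and $\beta$ nested with $\alpha'$, since all three cells then lie on one root-to-leaf path. Their records take $O(nD^2\tau)$ space.

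Now fix a ring and consider the cells $\beta<\alpha$. If the ring is fused, then $Q=L\cup R$ and $\Delta\subseteq\Gamma(\alpha',\beta)$, so its records have total size $O(\vol(\alpha'))$. If it is not fused and $Q=L$, then $\Delta\subseteq\Gamma(\alpha',\beta)\cup\Gamma(R,\beta)$, and hence
\[
s(L,\beta)\le|\Gamma(\alpha',\beta)|+\min\{\tau,\,|\Gamma(L,\beta)|,\,|\Gamma(R,\beta)|\}.
\]
The same bound holds for $R$. Because~\eqref{eq:fused} fails, these records have total size $O(\vol(\alpha')+\Theta)$. Each cell is the smaller cell of at most $D$ rings, so the sum over all rings is
\[
O(k^2nD^3+nD\Theta)=O(k^2n\log^3n).
\]

\noindent\emph{Construction.}
List all nonempty sets $\Gamma(\alpha,\beta)$ by going through the links. Represent $\gamma\in\Gamma(\alpha,\beta)$ by the point
\[
\bigl(\min(B_\gamma\cap\alpha),\ \max(B_\gamma\cap\alpha),\ \min(A_\gamma\cap\beta),\ \max(A_\gamma\cap\beta)\bigr),
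\]
and build range trees for each set. This takes $\tO(k^2n)$ time. For a ring $(\alpha,\alpha')$, a link lies in $\Gamma(L,\beta)$ exactly when its first coordinate is less than $\min\alpha'$. It lies in $\Gamma(R,\beta)$ exactly when its second coordinate exceeds $\max\alpha'$. So $\Gamma(Q,\beta)$ and $\Delta$ are each a disjoint union of at most two boxes. We can thus evaluate $s(Q,\beta)$, or a term of~\eqref{eq:fused}, in $\tO(1)$ time, and build a record in $\tO(s(Q,\beta))$ time.

It remains to find the cells $\beta$ to examine. Those nested with $\alpha'$ are enumerated directly. For $\beta<\alpha$, say that $\beta$ \emph{straddles} the ring if $\Gamma(L,\beta)$ and $\Gamma(R,\beta)$ are both nonempty. This holds exactly when the least first coordinate in $\Gamma(\alpha,\beta)$ is less than $\min\alpha'$ and the greatest second coordinate exceeds $\max\alpha'$. With one more range tree for each $\alpha$, we list straddling cells in $\tO(1)$ time each, stopping after $\Theta+1$ of them. The straddling cells are exactly those with a positive term in~\eqref{eq:fused}. So either we find $\Theta+1$ of them and the ring is fused, or we find all of them and can evaluate the sum.

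By the inclusions for $\Delta$ above, $s(Q,\beta)>0$ with $\beta<\alpha$ implies that $\Gamma(\alpha',\beta)\neq\emptyset$, or that the ring is not fused and $\beta$ straddles it. At most $\vol(\alpha')$ cells are of the first kind, and the base entries of $\alpha'$ list them. Those of the second kind have just been listed. The total time is therefore within a polylogarithmic factor of the space bound.
\end{proof}

\subsection{Data structure}

The oracle stores the following.
\begin{enumerate}
\item The tree $T$ with a level ancestor structure, and the sets $A(v)$.
\item For each vertex, its preferred child, the head of its path, and the top of its spine.
\item The tree of cells with an LCA structure, and pointers to the cells named in Lemma~\ref{lem:cells}.
\item The set of fused rings, in a dictionary, and the structure of Lemma~\ref{lem:count}.
\end{enumerate}
Including sparsification, this takes $O(k^2n\log^3n)$ space and $O(m)+\tO(k^2n)$ time, as claimed in Theorem~\ref{thm:main}.

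\section{Update and query algorithms}\label{sec:update}

\subsection{Update phase}

Given $F$, our goal is to label the inner pieces as Lemma~\ref{lem:query} requires.

\subsubsection{The core}

A hanging piece is \emph{loose} if its root is neither a preferred child nor a last child. All other pieces, including the inner ones, are \emph{core pieces}. Let $K$ be their union. A loose piece is a full subtree of $T$, so
\begin{equation}\label{eq:up}
\text{every ancestor of a vertex of $K$ lies in }K\cup F.
\end{equation}
Let $G_F$ be the graph on $K$ in which $a<b$ are adjacent if $a\in A_\gamma$ and $b\in B_\gamma$ for some live link $\gamma$.

\begin{lemma}\label{lem:core}
Two vertices of $K$ are connected in $G-F$ if and only if they are connected in $G_F$.
\end{lemma}
\begin{proof}
The ``if'' direction is Lemma~\ref{lem:links}(2). For the converse, take a path of $G-F$ between two vertices of $K$. Its edges inside $K$ are edges of $G_F$. No edge joins two different loose pieces. So each excursion outside $K$ stays in one loose piece $T(c)$, and it starts and ends in $N(c)\setminus F\subseteq K$. The vertex $c$ is a head. By Lemma~\ref{lem:chain}, every element of $N(c)\setminus F$ but the smallest is adjacent in $G_F$ to a smaller element. Hence $N(c)\setminus F$ is connected in $G_F$.
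\end{proof}

\subsubsection{Cutting the core into regions}

A non-last child $c$ of a failed vertex is \emph{exceptional} if it is preferred or if $T(c)\cap F\ne\emptyset$. At most $k$ children are of each kind. Those of the second kind are found by taking, for each $f\in F\setminus\{\rho\}$, the child toward $f$ of its nearest failed proper ancestor. Let $\cM_0$ consist of the following cells:
\begin{itemize}
\item for each $f\in F$, the cell $\block(f)$ and the cell $T(t)$, where $t$ is the top of the spine of $f$;
\item for each exceptional $c$, the cell $T(c)$.
\end{itemize}
Then $|\cM_0|\le4k$, and $V\in\cM_0$ because $\rho\in F$. A vertex set is \emph{clean} if it is contained in or disjoint from each cell of $\cM_0$.

\begin{lemma}\label{lem:clean}
A clean set is contained in $K$ or disjoint from $K$. A clean interval that meets $K$ is contained in one core piece.
\end{lemma}
\begin{proof}
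The set $V\setminus K$ is the union, over $f\in F$, of $\block(f)$ minus the subtrees of the exceptional children of $f$. This is a Boolean combination of cells of $\cM_0$, which gives the first claim.

Let $I$ be a clean interval, and say that $I$ \emph{respects} a set if it is contained in it or disjoint from it. For $f\in F$ with spine top $t$, the set $T(f)$ is the suffix of $T(t)$ that begins with $\block(f)$. Since $I$ is an interval and respects these two cells, it respects $T(f)$. Let $c$ be the root of a core piece, with parent $f$. Either $c$ is exceptional, or it is the last child and $T(c)=T(f)\setminus\block(f)$. In both cases $I$ respects $T(c)$. The piece is $T(c)$ minus the sets $T(f')$ for $f'\in F\cap T(c)$, so $I$ respects the piece.
\end{proof}

Close $\cM_0$ under LCAs in the tree of cells. Each cell of the closure has at most two maximal proper subcells in the closure, at most one under each child. Whenever it has two, add both of its children. Call the resulting $O(k)$ cells \emph{marked}. A marked cell $\alpha$ is of one of three kinds.
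\begin{itemize}
\item Both of its children are marked. Then it contributes no region.
\item It has no marked proper subcell. Then $\alpha$ is a \emph{region}, and its only side is $\alpha$.
\item It has a unique maximal marked proper subcell $\alpha'$. Then $\alpha\setminus\alpha'$ is a \emph{region}, and its sides are those of the ring $(\alpha,\alpha')$.
\end{itemize}
The regions partition $V$ and are clean. So each region is disjoint from $K$ or contained in it, and in the latter case we call it a \emph{core region}. By Lemma~\ref{lem:clean}, each side of a core region lies in one core piece. We recognize core regions by finding the piece of one vertex in each region. All of this takes $O(k^2)$ time.

The next lemma is the reason for the definition of fused rings.

\begin{lemma}\label{lem:fuse}
If a core region comes from a fused ring, then all its vertices are connected in $G-F$.
\end{lemma}
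\begin{proof}
Let the ring be $(\alpha,\alpha')$, with sides $L$ and $R$. Call a cell \emph{spoiled} if it contains a failed vertex or properly contains a cell of $\cM_0$. There are at most $5kD$ spoiled cells, so they contribute at most $5kD\tau$ to the sum in~\eqref{eq:fused}. Let $\delta(\beta)$ be the number of dead links $\gamma$ with $A_\gamma\cap\beta\ne\emptyset$. Then $\sum_\beta\delta(\beta)\le r(k+1)D$. As the sum in~\eqref{eq:fused} exceeds $\Theta$, some unspoiled cell $\beta<\alpha$ satisfies
\[
|\Gamma(L,\beta)|>\delta(\beta)\quad\text{and}\quad|\Gamma(R,\beta)|>\delta(\beta).
\]
So there are live links $\gamma\in\Gamma(L,\beta)$ and $\gamma'\in\Gamma(R,\beta)$. Choose $b\in B_\gamma\cap L$, $a\in A_\gamma\cap\beta$, $b'\in B_{\gamma'}\cap R$ and $a'\in A_{\gamma'}\cap\beta$.

The vertices $a<b$ lie on one root-to-leaf path, so $a$ is an ancestor of $b\in K$. Since $\beta$ has no failed vertex, \eqref{eq:up} gives $a\in K$. An unspoiled cell is clean, because cells are nested or disjoint. By Lemma~\ref{lem:clean}, $\beta$ lies in one core piece, so $a$ and $a'$ are connected in $G-F$. By Lemma~\ref{lem:links}(2), $b$ is connected to $a$, and $b'$ is connected to $a'$. Finally, each of $L$ and $R$ lies in one piece.
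\end{proof}

\subsubsection{The auxiliary graph}

The \emph{columns} are the nonempty sides of the core regions. The \emph{rows} are the probes of the core regions, meaning the cell itself for a region without a marked subcell, and the probes of the ring otherwise. There are $O(k)$ rows and columns. Each of the two families partitions $K$. Each row and each column lies in one component of $G-F$, where for fused rings we use Lemma~\ref{lem:fuse}.

A row $Q$ with outer cell $\alpha$ and a column $J$ form an \emph{admissible} pair if $\min J\le\max\alpha$. The column $J$ is a prefix or suffix of a marked cell $\beta$. If the pair is admissible, then $\beta$ is relevant to $Q$. Indeed, suppose $Q$ comes from the ring $(\alpha,\alpha')$. The marked cell $\beta$ contains $\alpha$, or lies in $\alpha'$, or is disjoint from $\alpha$. In the last case admissibility forces $\beta<\alpha$.

For an admissible pair we can therefore compute $C[Q,J]=\min\{\tau,|\Gamma(Q,J)|\}$ by Lemma~\ref{lem:count}. For other pairs set $C[Q,J]=0$. Define
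\[
M[Q,J]=C[Q,J]-|\{\gamma\in\Gamma(Q,J):\gamma\text{ is dead}\}|.
\]
For an admissible pair, $M[Q,J]\ge0$, and $M[Q,J]>0$ exactly when $\Gamma(Q,J)$ contains a live link. To see this, note that if $|\Gamma(Q,J)|\le\tau$, then $M[Q,J]$ is the number of live links in $\Gamma(Q,J)$. Otherwise a live link exists and $M[Q,J]\ge\tau-r=1$.

Let $\Xi$ be the bipartite graph on the rows and columns with two kinds of edges. It joins every admissible pair with $M[Q,J]>0$, and it joins every row to the one or two columns that it contains.

\begin{lemma}\label{lem:xi}
Two vertices of $K$ are connected in $G-F$ if and only if their columns are connected in $\Xi$.
\end{lemma}
\begin{proof}
Each node of $\Xi$ lies in one component of $G-F$. By Lemma~\ref{lem:links}(2), adjacent nodes lie in the same component. For the converse, by Lemma~\ref{lem:core} it suffices to consider an edge $ab$ of $G_F$ with $a<b$. Let $J$ be the column containing $a$ and let $Q$ be the row containing $b$. The pair is admissible, and $\Gamma(Q,J)$ contains a live link. So $J$ is adjacent to $Q$, and $Q$ is adjacent to the column containing $b$.
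\end{proof}

\subsubsection{Searching the auxiliary graph}

Writing down $M$ entry by entry would take $O(k^2r)$ time. Instead we test sums of its entries, following the idea of Long and Saranurak~\cite{LS22}.

\begin{lemma}\label{lem:search}
The components of $\Xi$ can be computed in $O(k^2\log^2k)$ time.
\end{lemma}
\begin{proof}
For a row $Q$, let $b_Q$ be the $0/1$ vector, indexed by the dead links, that records whether $B_\gamma$ meets $Q$. For a column $J$, let $a_J$ record in the same way whether $A_\gamma$ meets $J$. Let $e_Q$ be the unit vector of $Q$, indexed by the rows, and put
\[
u_Q=(e_Q,\,-b_Q),\qquad v_J=(C[\cdot,J],\,a_J).
\]
Then $M[Q,J]=\langle u_Q,v_J\rangle$. These vectors have dimension $O(r)$. By Lemma~\ref{lem:count}, they are all computed in $O(k^2\log k+kr)$ time.

We run a graph search over the edges of the first kind, and afterwards merge components along the $O(k)$ edges of the second kind. Sort the columns by their left ends, and the rows by the right ends of their outer cells. The admissible partners of a row then form a prefix of the columns, and those of a column form a suffix of the rows.

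Maintain a balanced binary tree over the columns. Each node stores the sum of $v_J$ over the undiscovered columns below it. To find an undiscovered neighbor of a row $Q$, cover its admissible prefix exactly by $O(\log k)$ nodes, and take the inner product of $u_Q$ with each stored sum. Each result is a sum of nonnegative entries of $M$. If all results are zero, there is no such neighbor. Otherwise we descend from a node with a positive result, always to a child with a positive result, and reach a neighbor. When a column is discovered, we subtract its vector from the sums on its path to the root. A second tree, over the rows, finds undiscovered neighbors of columns in the same way.

Each of these operations takes $O(r\log k)$ time. Each attempt to find a neighbor either discovers a node of $\Xi$ or finishes one, so there are $O(k)$ operations. The total is $O(kr\log k)=O(k^2\log^2k)$.
\end{proof}

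\subsubsection{Complete update process}

\begin{enumerate}
\item List the inner pieces and the dead links, in $O(k^2)$ time.
\item Compute the marked cells, the core regions, and the rows and columns, in $O(k^2)$ time.
\item Compute the components of $\Xi$ by Lemma~\ref{lem:search}.
\item Label each inner piece by the component of the column that contains its root.
\end{enumerate}
The labels are correct by Lemma~\ref{lem:xi}, and the update takes $O(k^2\log^2k)$ time.

\subsection{Query phase}

Queries are answered in $O(k)$ time by Lemma~\ref{lem:query}.

To obtain the bounds in terms of $d$, sparsify the input once for $k$, and build the oracle for $k$ and for every power of two below $k$. The space and preprocessing bounds form geometric series. An update with $d$ failures, and the queries after it, use the oracle with the smallest parameter that is at least $d$. This completes the proof of Theorem~\ref{thm:main}.

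\section{Trading update time for linear space}\label{sec:linear}

We now prove Theorem~\ref{thm:linear}. We keep $T$ and the sets $A(v)$, which take $O(kn)$ space. By Lemma~\ref{lem:query}, it suffices to determine in $O(k^4)$ time which roots of inner pieces are connected in $G-F$. We call these at most $k$ vertices \emph{terminals}.

\begin{theorem}[Korhonen~\cite{Kor25}, applied with parameter $k+1$]\label{thm:kor}
In $k^{O(k^2)}n+O(m)$ time one can deterministically compute a tree decomposition $(\cT,\bag)$ of $G$ with the following properties. Adjacent bags share at most $k$ vertices. No separation of $G$ of order at most $k$ has more than $k$ vertices of one bag on each side.
\end{theorem}

In particular, at most one component of $G-F$ contains more than $k$ vertices of any given bag. We call this property \emph{unbreakability}.

Root $\cT$, and contract every node whose bag is contained in its parent's bag. This leaves $O(n)$ nodes. Let $\adh(x)$ be the intersection of $\bag(x)$ with the parent's bag, and let it be empty at the root. The \emph{home} of a vertex is the topmost node whose bag contains it. Assign each edge of $G$ to the topmost node whose bag contains both its ends.

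\paragraph{Strips and summaries.}
The \emph{strip} $S(x)$ is the subtree of $\cT$ at $x$, and its \emph{boundary} is $\adh(x)$. For a proper descendant $y$ of $x$, the strip $S(x,y)$ is $S(x)\setminus S(y)$, with boundary $\adh(x)\cup\adh(y)$. A vertex that occurs in bags both inside and outside a strip lies in its boundary.

A graph $H$ containing the boundary \emph{represents} a strip $S$ if the following hold for every $F$ with $|F|\le k$ that has no vertex with home in $S$.
\begin{enumerate}
\item[(a)] Two boundary vertices joined by a path of $G-F$ whose edges are assigned to $S$ are connected in $H-F$.
\item[(b)] The ends of every edge of $H-F$ are connected in $G-F$.
\end{enumerate}
A \emph{summary} is a representing graph whose vertex set is the boundary. Summaries are a relaxed form of the torsos of~\cite{PSSTV22,LLPSW26}.

Suppose $H$ represents $S$ and all its non-boundary vertices have their homes in $S$, so that they do not fail. Then we obtain a summary by \emph{elimination}: join two boundary vertices whenever $H$ has a path between them with no other boundary vertex. With one search from each boundary vertex, this takes $O(k)$ times the size of $H$.

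\paragraph{Preprocessing.}
Working bottom-up, let $H_x$ be the graph on $\bag(x)$ formed by the edges assigned to $x$ and the summaries of $S(z)$ for the children $z$ of $x$. It represents $S(x)$, and elimination gives a summary of $S(x)$. These graphs have total size $O(k^2n)$ and take $O(k^3n)$ time to compute. We store $H_x$ as a simple graph with doubly linked adjacency lists and a multiplicity on each edge. Each child keeps pointers to the edges of its summary, so that the summary can be removed or restored in $O(k^2)$ time.

Next let $z$ be a child of $x$. Removing the summary of $S(z)$ from $H_x$ leaves a graph that represents $S(x,z)$. Elimination could be too slow here, so we truncate it. Search from each boundary vertex $u$ without continuing through other boundary vertices. Stop as soon as $k+1$ non-boundary vertices have been found, and in that case call $u$ \emph{large}. A search expands at most $k+1$ vertices and scans $O(k)$ edges at each.

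Join every non-large $u$ to the boundary vertices it reached, and join all large vertices to each other. This includes every edge that elimination would produce, so (a) holds. A surviving large vertex is connected in $G-F$ to $k+1$ vertices of $\bag(x)$, so (b) holds by unbreakability. We thus obtain a summary of $S(x,z)$ in $O(k^3)$ time.

For $x,y,z$ in order on a downward path, the union of summaries of $S(x,y)$ and $S(y,z)$ represents $S(x,z)$. Its non-boundary vertices lie in $\adh(y)\setminus\adh(x)$ and have their homes in $S(x,y)$. So elimination composes the two summaries in $O(k^3)$ time.

Now take a centroid decomposition of $\cT$. For each node $y$, consider the $O(\log n)$ centroids $c\neq y$ whose parts contain $y$. If $c$ is an ancestor or descendant of $y$ in $\cT$, store at $y$ a summary of the strip between them. Each such summary is obtained by at most one composition, from the summary at the next node toward $c$. The total time is $O(k^3n\log n)$.

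A summary is a matrix of $O(k^2)$ \emph{bits}, indexed by positions in the two adhesion lists. We pack the summaries of $y$ into one array, indexed by the level of $c$. It occupies $O(k^2\log n)$ bits, which is $O(k^2)$ words. So the total space is $O(k^2n)$. For an ancestor $x$ of $y$, their LCA in the centroid tree lies on the path between them. Hence $S(x,y)$ is a disjoint union of at most two stored strips, whose summaries can be read in $O(k^2)$ time.

\paragraph{Update.}
Let $Y$ be the LCA closure of the root of $\cT$ and the homes of all failed vertices and terminals. Then $|Y|=O(k)$. For each non-root $y\in Y$, let $x$ be its nearest proper ancestor in $Y$, and call the child $z$ of $x$ toward $y$ \emph{affected}. The nodes of $\cT$ are partitioned into three kinds of parts:
\begin{itemize}
\item the single nodes of $Y$;
\item the strips $S(z)$, for unaffected children $z$ of nodes of $Y$;
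\item $O(k)$ stored strips that make up the strips $S(z,y)$ with $z\ne y$.
\end{itemize}
No failed vertex or terminal has its home in any of these strips. For $x\in Y$, obtain $H'_x$ from $H_x$ by removing the summaries of the affected children. This takes $O(k^3)$ time in total.

Let $G^*$ be the union of the graphs $H'_x$ and the summaries of the $O(k)$ stored strips, with $F$ deleted. Two terminals are connected in $G^*$ exactly when they are connected in $G-F$. One direction is (b). For the other, split a path of $G-F$ into maximal subpaths whose edges are assigned to one part. If the part is a strip, the ends of the subpath lie in its boundary, and (a) applies.

The \emph{ports} of $x\in Y$ are the survivors in $\adh(x)$, the survivors in the adhesions of its affected children, and the terminals with home $x$. There are $O(k^2)$ ports over all $x$, counted with repetition. The graph $H'_x-F$ meets the rest of $G^*$ only in ports of $x$.

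From each port $u$ of $x$, search $H'_x-F$ until $k+1$ vertices have been found or the component is exhausted. This takes $O(k^2)$ time. In the first case join $u$ to a new vertex $g_x$. In the second case join $u$ to the ports of $x$ that were found. Ports connected in $H'_x-F$ are connected by the new edges. By unbreakability, all ports joined to $g_x$ are connected in $G-F$.

The new edges, together with the summaries of the stored strips minus $F$, form a graph with $O(k^3)$ edges. In it, two terminals are connected exactly when they are connected in $G-F$. We compute its components and then restore the graphs $H_x$. The update takes $O(k^4)$ time, which proves Theorem~\ref{thm:linear}.

\section{Discussions and Open Problems}\label{sec:open}

Theorem~\ref{thm:main} shows that $n$-independent update time requires neither large space nor exponential dependence on $k$. Three gaps remain.

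\begin{enumerate}
\item \textbf{Update time exactly $O(k^2)$.} We fall short of this bound by two factors of $\log k$. One is the number of zones containing a vertex, and the other is the binary search in Lemma~\ref{lem:search}. Can either be removed?
\item \textbf{Both theorems at once.} Our linear-space oracle still needs Theorem~\ref{thm:kor} and has update time $O(k^4)$. Is there an oracle with $O(n\,\poly(k))$ space and the three time bounds of Theorem~\ref{thm:main}?
\item \textbf{Optimal dependence on $k$ in the space.} With $n$-dependent updates, $\tO(kn)$ space suffices~\cite{LS22,BFSW26}. Can the same space be reached with $n$-independent updates?
\end{enumerate}

\begin{thebibliography}{LLPSW26}
\small
\bibitem[Ben79]{Ben79} J.~L. Bentley. Decomposable searching problems. \emph{Information Processing Letters}, 1979.
\bibitem[BF04]{BF04} M.~A. Bender and M.~Farach-Colton. The level ancestor problem simplified. \emph{Theoretical Computer Science}, 2004.
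\bibitem[BFSW26]{BFSW26} S.~Bhattacharya, E.~Farokhnejad, T.~Saranurak and H.~Wang. Connectivity oracles under vertex failures via a simple and fast low-degree Steiner forest decomposition. arXiv:2609.02388, 2026.
\bibitem[BS19]{BS19} J.~van den Brand and T.~Saranurak. Sensitive distance and reachability oracles for large batch updates. FOCS 2019.
\bibitem[DP10]{DP10} R.~Duan and S.~Pettie. Connectivity oracles for failure prone graphs. STOC 2010.
\bibitem[DP20]{DP20} R.~Duan and S.~Pettie. Connectivity oracles for graphs subject to vertex failures. \emph{SIAM Journal on Computing}, 2020.
\bibitem[HKNS15]{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
\bibitem[HMP01]{HMP01} T.~Hagerup, P.~B. Miltersen and R.~Pagh. Deterministic dictionaries. \emph{Journal of Algorithms}, 2001.
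\bibitem[HT84]{HT84} D.~Harel and R.~E. Tarjan. Fast algorithms for finding nearest common ancestors. \emph{SIAM Journal on Computing}, 1984.
\bibitem[Kor25]{Kor25} T.~Korhonen. Linear-time algorithms for $k$-edge-connected components, $k$-lean tree decompositions, and more. STOC 2025. arXiv:2411.02658.
\bibitem[Kos23]{Kos23} E.~Kosinas. Connectivity queries under vertex failures: not optimal, but practical. ESA 2023. arXiv:2305.01756.
\bibitem[Kos25]{Kos25} E.~Kosinas. An optimal 3-fault-tolerant connectivity oracle. ICALP 2025.
\bibitem[LLPSW26]{LLPSW26} X.~Li, Y.~Long, D.~Pidugu, T.~Saranurak and B.~Wang. Connectivity oracle under vertex failures by shortcutting unbreakable decomposition. ICALP 2026. Full version: arXiv:2605.07168.
\bibitem[LS22]{LS22} Y.~Long and T.~Saranurak. Near-optimal deterministic vertex-failure connectivity oracles. FOCS 2022. arXiv:2205.03930.
\bibitem[LW24]{LW24} Y.~Long and Y.~Wang. Better decremental and fully dynamic sensitivity oracles for subgraph connectivity. ICALP 2024.
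\bibitem[NI92]{NI92} H.~Nagamochi and T.~Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. \emph{Algorithmica}, 1992.
\bibitem[PSSTV22]{PSSTV22} M.~Pilipczuk, N.~Schirrmacher, S.~Siebertz, S.~Toru\'nczyk and A.~Vigny. Algorithms and data structures for first-order logic with connectivity under vertex failures. ICALP 2022. arXiv:2111.03725.
\bibitem[PT06]{PT06} M.~P\u{a}tra\c{s}cu and M.~Thorup. Time-space trade-offs for predecessor search. STOC 2006.
\bibitem[ST83]{ST83} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{Journal of Computer and System Sciences}, 1983.
\end{thebibliography}

\end{document}
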